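\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\bR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\fM}{\mathfrak M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Maximal averages and concentration near hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Iosevich--Sawyer--Stein conjecture for smooth finite type hypersurfaces in $\bR^d$ when $d\le6$, and in every dimension when the Fourier decay rate $\rho$ is at most $1/\lceil d/2\rceil$. In these cases the critical exponent of the maximal operator, if larger than $2$, is determined by the mass of thin slabs, with no transversality assumption. For all $d$ and $\rho\le1/2$ we obtain boundedness for $p>1/\rho+2-4\rho$. We also disprove the integrability conjecture of Iosevich--Sawyer by a polynomial graph in $\bR^6$.
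\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\bR^d$, $d\ge2$, be a smooth hypersurface, and let $\mu$ be its surface measure multiplied by a nonnegative function in $C_c^\infty(\Gamma)$. We assume that $\Gamma$ is of finite type on $\supp\mu$, that is, it has no contact of infinite order with a hyperplane there. Set
\[
\mu_t*f(x)=\int f(x-ty)\,d\mu(y),\qquad M_\mu f=\sup_{t>0}|\mu_t*f|.
\]
The bounds for spheres are due to Stein \cite{St} and Bourgain \cite{Bo}. For degenerate hypersurfaces, Stein ($\rho=1/2$) and Iosevich--Sawyer \cite{IS2} proposed the following.

\begin{conjecture}\label{conj}
If $|\widehat\mu(\xi)|\lesssim|\xi|^{-\rho}$ with $0<\rho\le1/2$, then $M_\mu$ is bounded on $L^p$ for $p>1/\rho$.
\end{conjecture}

Iosevich \cite{I} treated $d=2$, and Ikromov--Kempe--M\"uller \cite{IKM} treated $d=3$ under \emph{transversality}, which means that no affine tangent plane contains the origin. S.~Oh \cite{Oh} settled $\rho=1/2$ in all dimensions. For $d\ge4$ and $\rho<1/2$, the sharp results we know of concern special classes, such as convex hypersurfaces \cite{IS2}, those satisfying a condition on the Newton polyhedron \cite{Gre}, and polynomial graphs in $\bR^4$ with zero Gaussian curvature \cite{IT}.

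Lee--Lee--Oh--Oh \cite[Theorem 1.3]{LLOO} proved that near a non-transversal point of an analytic hypersurface, $M_\mu$ is bounded for all $p>2$. They conjectured that for compact analytic $\Gamma$ and $p_{cr}\ge2$, boundedness for all $p>p_{cr}$ is equivalent to Fourier decay of every order less than $1/p_{cr}$ away from the non-transversal points \cite[Conjecture 1.4]{LLOO}. They proved this for $p_{cr}=2$, and asked for which smooth hypersurfaces their Theorem 1.3 persists.

\subsection{A criterion for maximal bounds}
We treat transversal and non-transversal points together through the condition
\begin{equation}\label{slab}
\mu\{x:|\xi\cdot x-1|\le\delta\}\le C_p\,\delta^{1/p}\qquad\text{for all }\xi\in\bR^d,\ \delta>0.
\end{equation}

\begin{theorem}\label{main}
Let $p_{cr}\ge2$. Suppose that $d\le6$, or $p_{cr}\ge\lceil d/2\rceil$, or $p_{cr}=2$. Then $M_\mu$ is bounded on $L^p(\bR^d)$ for all $p>p_{cr}$ if and only if \eqref{slab} holds for all $p>p_{cr}$.
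\end{theorem}

\begin{corollary}\label{cor}
Conjecture \ref{conj} holds if $d\le6$ or $\rho\le1/\lceil d/2\rceil$. Conjecture 1.4 of \cite{LLOO} holds if $d\le6$ or $p_{cr}\ge\lceil d/2\rceil$.
\end{corollary}

The case $p_{cr}=2$ of Theorem \ref{main} answers the question of \cite{LLOO} among smooth hypersurfaces of finite type.

Thin pieces of $\Gamma$ can resemble submanifolds of high codimension, for which local smoothing alone does not give sharp maximal bounds \cite{BH}. We prove instead a space-time estimate weighted by a negative power of a positive average, and then absorb the weight into the maximal function. The weighted decoupling we use is a variant of the refined decoupling of \cite{GIOW}. Gan--Oh--Shin \cite{GOS} recently used refined decoupling to obtain the sharp range $p>d$ for nondegenerate curves, and we claim no new result for those. Our main task is to reduce a degenerate hypersurface to curves without a power loss. A dimension count shows that hyperplanes with high contact move in one-parameter families, and this is the source of the restriction on $d$.

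\subsection{Arbitrary dimensions and uniformity}
We do not settle the range $d\ge7$, $2<p_{cr}<\lceil d/2\rceil$. There we have a bound whose loss is less than $2$ and independent of $d$.

\begin{theorem}\label{alld}
Let $d\ge2$ and $p_{cr}\ge2$. If \eqref{slab} holds for all $p>p_{cr}$, then $M_\mu$ is bounded on $L^p$ for $p>p_{cr}+2-4/p_{cr}$. In particular, Fourier decay of order $\rho\le1/2$ gives $p>1/\rho+2-4\rho$.
\end{theorem}

Iosevich--Sawyer also conjectured that for $p>2$ it suffices that $\dist(\cdot,H)^{-1/p}$ be locally integrable on $\Gamma$ for each hyperplane $H\not\ni0$ \cite[Conjecture 1]{IS2}. The uniformity in \eqref{slab} cannot be dropped in this way.

\begin{proposition}\label{example}
There is a transversal piece of a polynomial graph in $\bR^6$ on which $\dist(\cdot,H)^{-1/p}$ is locally integrable for every hyperplane $H$ and every $p>2$, but whose maximal operator is unbounded on $L^p$ for $p<256/127$.
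\end{proposition}

\subsection*{Organization}
Section \ref{s:pre} reduces the theorems to two weighted estimates. One follows from the $L^2$ bounds of Section \ref{s:L2}. The other is proved in Section \ref{s:proof}, using the geometric lemmas of Section \ref{s:jets}. The appendix proves Proposition \ref{example}.

\subsection*{Notation}
\begin{enumerate}
\item $Q=(0,1)^n$. The parameter $\lambda$ is large, $\eps>0$ is small, and $L=\lambda^\eps$.
\item Polynomials have degree, and semialgebraic sets and maps have complexity, bounded independently of $\lambda$. Implicit constants may depend on these bounds and on $\eps$. \emph{Exponents} $C,c>0$ depend only on $d,n,p$.
\item $\beta\in C_c^\infty((-2,2))$ satisfies $0\le\beta\le1$ and equals $1$ on $[-1,1]$.
\item $\fM\Psi$ is the Euclidean norm of the collection of $2\times2$ minors of the Jacobian matrix of a map $\Psi$.
\end{enumerate}

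\section{Preliminaries}\label{s:pre}

\subsection{Semialgebraic sets}
We use quantifier elimination, cell decomposition and semialgebraic choice \cite{BCR}, together with the following facts. Here $Y\subset Q$ is semialgebraic.

\begin{itemize}
\item[(S1)] For each $r$, $Y$ is a union of $O(1)$ sets $\phi(Q)$, where $\phi$ is a semialgebraic $C^r$ map whose derivatives of orders $1,\dots,r$ are bounded by $1$ (Yomdin--Gromov; see \cite{Bu}).
\item[(S2)] For $\delta\le1$, the $\delta$-neighborhood of $\partial Y$ has measure $O(\delta)$ \cite{YC}.
\item[(S3)] For a polynomial $P$ and $A,v>0$, the set of $\tau$ with $|\{y\in Y:|P(y)+\tau|\le A\}|>v$ is a union of $O(1)$ intervals. Indeed, these volumes are definable in the $o$-minimal structure $\bR_{an,exp}$ \cite{CM}.
\item[(S4)] If a polynomial $P_0$ vanishes at all common real zeros of $P_1,\dots,P_l$, then $|P_0(x)|\le A(1+|x|)^A(\sum_{i\ge1}|P_i(x)|)^{1/A}$ for some $A$ (\L ojasiewicz's inequality in the form of \cite{Ho}).
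\end{itemize}

\begin{lemma}\label{smooth}
Let $\Psi$ be a semialgebraic map on $Q$ with $|\Psi|\lesssim1$, let $r$ be fixed, and let $K\ge1$. Outside a semialgebraic set of measure $O(1/K)$, every point is the center of a ball of radius $1/K$ in $Q$ on which $\Psi$ is $C^r$ and $|\partial^\alpha\Psi|\lesssim K^{|\alpha|}$ for $|\alpha|\le r$.
\end{lemma}

\begin{proof}
We may take $\Psi$ scalar with $|\Psi|\le1$. It is $C^r$ off a closed semialgebraic null set. The set where $|\partial^\alpha\Psi|\le K^{|\alpha|}$ and $|\partial_i\partial^\alpha\Psi|>K^{|\alpha|+1}$ meets almost every line parallel to the $i$th axis in $O(1)$ intervals, each of length at most $2/K$. Remove the $1/K$-neighborhoods of all these sets and of $\partial Q$, and use (S2).
\end{proof}

For a map defined on a subset of $Q$, we apply the lemma to its extension by zero together with the indicator of the subset. The balls centered in the subset then lie in it.

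\subsection{Weighted estimates}
Let $\Phi:\bR^n\to\bR^d$ be a polynomial map with bounded coefficients. For $\zeta=(\xi,\tau)\in\bR^d\times\bR$ put
\[
H_\zeta(y)=\tau+\xi\cdot\Phi(y).
\]
Fix a constant $\Delta\ge1$. Let $Y\subset Q$ be semialgebraic and $\Omega\subset\{|\zeta|\le\lambda\}$ be measurable. A measurable family $(g_y)_{y\in Y}$ of functions on $\bR^{d+1}$ is \emph{admissible}, with majorant $F\in L^2(\bR^d)$, if
\[
|g_y|\le1,\qquad|\widehat{g_y}(\zeta)|\le F(\xi)\,\one_\Omega(\zeta)\,\one_{\{|H_\zeta(y)|\le\Delta\}}.
\]
We disregard null sets $\Omega$, for which $g_y=0$. Then $|z|_\Omega=\sup_{\zeta\in\Omega}|z\cdot\zeta|$ is a norm. A function $\nu\ge0$ is \emph{slow} for $\Omega$ if
\[
\nu(z+z')\le(1+|z'|_\Omega/L)^{d+2}\nu(z)\qquad(z,z'\in\bR^{d+1}).
\]
Slowness is preserved by sums, by convolution with positive measures, and by enlarging $\Omega$.

Let $p\ge2$ and $q=2p-2$. We say that the family \emph{has constant} $D$ if there is a measurable family of slow probability densities $\nu_y$ such that
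\begin{equation}\label{weighted}
\int|u|^qU^{2-p}\le D\|F\|_2^2,\quad\text{where}\quad u=\int_Yg_y\,dy,\quad U=\int_Y|g_y|*\nu_y\,dy.
\end{equation}
Let $D_p(Y,\Omega)$ be the infimum of the $D$ that work for all admissible families, and put
\[
S_p(Y,\Omega)=\sup_{\zeta\in\Omega,\ A\ge1}A^{-1}|\{y\in Y:|H_\zeta(y)|\le A\}|^p.
\]

\begin{lemma}\label{basic}
\textup{(a)} Suppose $g_y=\sum_{i=1}^Ng_y*k_{y,i}$, where the measures $k_{y,i}$ have total variation $O(1)$. If each piece $(g_y*k_{y,i})_y$ has constant $D$, then $(g_y)$ has constant $O(N^qD)$.

\textup{(b)} For $2\le r\le p$ we have $D_p\lesssim L^C|Y|^{p-r}D_r$. In particular, $D_p\lesssim L^C|Y|^p$.
\end{lemma}

\begin{proof}
Let $\nu^0$ be the probability density proportional to $(1+|z|_\Omega/L)^{-d-2}$. It is slow.

(a) The function $|a|^{q/p}b^{1-q/p}$ is convex and homogeneous of degree one. Hence
\begin{equation}\label{subadd}
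(u,U)\mapsto\Big(\int|u|^qU^{2-p}\Big)^{1/p}\quad\text{is subadditive.}
\end{equation}
Take $\nu_y$ proportional to $\nu^0+\sum_i|k_{y,i}|*\nu_{y,i}$. Then $\sum_iU_i\lesssim NU$, and (a) follows.

(b) A reproducing kernel adapted to the John ellipsoid of the convex hull of $\Omega\cup(-\Omega)$ gives $|g_y|\lesssim L^{d+1}|g_y|*\nu^0$. After replacing $\nu_y$ by $(\nu_y+\nu^0)/2$, we have $|u|^2/U\lesssim L^{d+1}|Y|$. This proves the first claim. Plancherel's theorem gives $D_2\lesssim|Y|^2$.
\end{proof}

Part (a) applies to partitions of $Y$, to smooth partitions of frequency space into cubes, and to multipliers $\beta(|\mathcal L_y\zeta|)$ with arbitrary linear maps $\mathcal L_y$. We refer to $N^q$ as the \emph{cost} of the splitting. The pieces are admissible after division by a constant.

\begin{proposition}\label{key}
Let $p\ge2$. If $p=2$, or $n=1$, or $d\le6$, or $p>\lceil d/2\rceil$, then
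\[
D_p(Y,\Omega)\lesssim L^C\big(S_p(Y,\Omega)+\lambda^{-1}\big).
\]
\end{proposition}

\begin{proposition}\label{keyall}
Let $n=d-1$ and $\Phi(y)=(y_0+y,\gamma(y))$. Let $h>2$, $0<a\le1$ and $1\le\Lambda\le\lambda$. If $a^hS_h(Y,\Omega)\lesssim\Lambda^{-1}$, then $a^pD_p(Y,\Omega)\lesssim L^C\Lambda^{-1}$ for $p=h+2-4/h$.
\end{proposition}

Positivity enters in the next lemma. For dyadic $1\le\Lambda\le\lambda$, let $\Omega_\Lambda=\{|\zeta|\le\lambda:1+|\tau|\sim\Lambda\}$.

\begin{lemma}\label{absorb}
For every nonnegative family admissible for $\Omega=\{|\zeta|\le\lambda\}$,
\[
\int\sup_tu(x,t)^p\,dx\lesssim(\log\lambda)^q\max_\Lambda\big(\Lambda D_p(Y,\Omega_\Lambda)\big)\|F\|_2^2.
\]
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the best constant in front of $\|F\|_2^2$ over all such families, and let $\mathcal D$ be the maximum on the right. Bernstein's inequality in $t$ gives $\mathcal C\lesssim\lambda$, so $\mathcal C$ is finite.

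Decompose $u=\sum_\Lambda u_\Lambda$, where $u_\Lambda=u*k_\Lambda$ is localized dyadically in $\tau$. Let $U_\Lambda$ be the weight in \eqref{weighted} for $(g_y*k_\Lambda)$. Bernstein's inequality gives
\[
\sup_t|u_\Lambda|^q\lesssim\Lambda\,(\sup_tU_\Lambda)^{p-2}\int|u_\Lambda|^qU_\Lambda^{2-p}\,dt.
\]
Since $q-p=p-2$, H\"older's inequality yields
\[
\int\sup_t|u_\Lambda|^p\,dx\lesssim\big(\mathcal D\|F\|_2^2\big)^{p/q}\Big(\int\sup_tU_\Lambda^p\,dx\Big)^{1-p/q}.
\]
Now $U_\Lambda\le\int_Yg_y*|k_\Lambda|*\nu_y\,dy$. Up to a constant, the integrand is again a nonnegative admissible family with majorant $F$. Thus $\mathcal C\lesssim(\log\lambda)^p\mathcal D^{p/q}\mathcal C^{1-p/q}$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{main} and \ref{alld}]
Necessity is a uniform version of the test in \cite{IS1}; compare \cite[Section 5]{LLOO}. Let $\xi\ne0$, and let $f$ be the indicator of $\{|\xi\cdot x|\le2\delta,\ |x|\le R\}$ with $R$ large. If $|x|\le R/2$ and $\xi\cdot x\in[1,2]$, the choice $t=\xi\cdot x$ shows that $M_\mu f(x)$ is at least the left side of \eqref{slab}. Letting $R\to\infty$, we see that boundedness on $L^p$ implies \eqref{slab}.

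For sufficiency, a partition of unity and a rotation reduce us to a small graph $(y_0+y,\gamma(y))$, $y\in Q$, with smooth density $0\le\psi\le1/2$. Let $P_\lambda$ be the Littlewood--Paley projection. If a derivative of $\gamma$ of order $k\ge2$ does not vanish, then \cite[Theorem 1.3]{Oh} gives $L^{p_1}$ local smoothing of every order less than $2/p_1$ for $p_1\ge\max(4k-4,6)$. By Sobolev embedding, for all large finite $p_1$,
\begin{equation}\label{decay}
\Big\|\sup_{1\le t\le2}|\mu_t*P_\lambda f|\Big\|_{p_1}\lesssim\lambda^{-1/(2p_1)}\|f\|_{p_1}.
\end{equation}
It suffices to prove, for each $p$ in the claimed range and each $\eps>0$, that
\begin{equation}\label{restricted}
\Big\|\sup_{1\le t\le2}|\mu_t*P_\lambda\one_E|\Big\|_p^p\lesssim L^C|E|.
\end{equation}
Indeed, interpolation with \eqref{decay} then gives a negative power of $\lambda$ throughout the open range. The usual Littlewood--Paley argument passes to $t>0$, as in \cite[Section 2.1]{LLOO}.

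The kernel of $P_\lambda$ is dominated by a constant times a probability density $w_\lambda$ whose spectrum lies in a ball of radius a small multiple of $\lambda$. Choose a Schwartz function $0\le\chi\le1$, positive on $[1,2]$, with $|\widehat\chi|\le\one_{[-1,1]}$. Put
\[
g_y(x,t)=\chi(t)\,(\one_E*w_\lambda)\big(x-t(y_0+y,\gamma(y))\big).
\]
Split $Q$ into cubes of side $1/L$. On each, approximate $\gamma$ and $\psi$ within $\lambda^{-2}$ by Taylor polynomials $\tilde\gamma$ and $\tilde\psi$. Then $(g_y)$ is nonnegative and admissible for $\Phi(y)=(y_0+y,\tilde\gamma(y))$, with $F=|\widehat{\one_E}|$.

The region $\psi\lesssim1/\lambda$ is handled by the bound $\mathcal C\lesssim\lambda$. The rest of the cube splits into $O(\log\lambda)$ sets $Y=\{a/2<\tilde\psi\le a\}$ on which $\psi\sim a$. For every $h>p_{cr}$, \eqref{slab} gives $a^hS_h(Y,\Omega_\Lambda)\lesssim\Lambda^{-1}$. Proposition \ref{key} with $p=h$, or Proposition \ref{keyall}, gives $a^p\Lambda D_p(Y,\Omega_\Lambda)\lesssim L^C$. Lemma \ref{absorb} now yields \eqref{restricted}. The case $p_{cr}=2$ of Theorem \ref{main} is contained in Theorem \ref{alld}.

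Finally, suppose $\mu$ has Fourier decay of order $\rho\le1/2$. A slab with unit normal $e$ and width $w$ has measure at most a constant times $w\int_{|s|\le1/w}|\widehat\mu(se)|\,ds\lesssim w^\rho$. For $\delta\le1/2$, the slab in \eqref{slab} meets $\supp\mu$ only if $|\xi|\gtrsim1$. So \eqref{slab} holds for $p\ge1/\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion follows from the last paragraph and Theorem \ref{main}. For the second, maximal bounds imply the decay by \cite[Theorem 1.5]{LLOO}. Conversely, \cite[Theorem 1.3]{LLOO} handles a neighborhood of the compact set of non-transversal points. Elsewhere, the assumed decay implies finite type and \eqref{slab}, so Theorem \ref{main} applies.
\end{proof}

\section{Proof of Proposition \ref{keyall}: $L^2$ bounds}\label{s:L2}

\subsection{Proposition \ref{key} for $p=2$}
We use (S3) in the manner of the stationary set method \cite{BGZZ}. Fix $\xi$, and let $\varphi(\tau)=|\{y\in Y:|H_{(\xi,\tau)}(y)|\le\Delta\}|$. By Plancherel's theorem, it suffices to bound $\int\one_\Omega(\xi,\tau)\varphi(\tau)^2\,d\tau$. Since $\int\varphi\lesssim1$, the region $\varphi\le2/\lambda$ contributes $O(1/\lambda)$.

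For dyadic $v\in[1/\lambda,1]$, the set $\{\varphi>v\}$ consists of $O(1)$ intervals $I$. Suppose $\tau_0\in I$ and $(\xi,\tau_0)\in\Omega$. Put $A=|I|+\Delta$ and $X=|\{y\in Y:|H_{(\xi,\tau_0)}|\le A\}|$. Then $v\le X$ and $v|I|\le2\Delta X$, so $v^2|I|\lesssim X^2/A\le S_2$. Summing, we obtain
\begin{equation}\label{L2}
D_2(Y,\Omega)\lesssim S_2(Y,\Omega)\log\lambda+\lambda^{-1}.
\end{equation}

\subsection{Decomposition by curvature}
As in \cite{Oh,LLOO}, split $Y$ according to $|D^2\gamma|\sim b$ for dyadic $b\gtrsim1/\lambda$, requiring only $|D^2\gamma|\lesssim b$ in the lowest class. By (S1), each class is a union of $O(1)$ sets $Y_1$ in which any two points are joined by a path of length $O(1)$. Split $Y_1$ into the sets
\[
Y_2=\{y\in Y_1:r<\dist(y,\bR^n\setminus Y_1)\le2r\},\qquad r\ge1/\lambda\ \text{dyadic}.
\]
By (S2), the remainder has measure $O(1/\lambda)$, so Lemma \ref{basic}(b) handles it. Also $\omega:=a|Y_2|\lesssim r$. By Lemma \ref{basic} and \eqref{L2}, it remains to show that
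\begin{equation}\label{goal}
a^2S_2(Y_2,\Omega)\lesssim\Lambda^{-1}\omega^{2-p}.
\end{equation}

Fix $\zeta\in\Omega$ and $A\ge1$. Write $H=H_\zeta$, and suppose $X=\{y\in Y_2:|H|\le A\}$ is nonempty. Put
\[
G=b|\xi_d|+\sup_{Y_1}|\nabla H|,\qquad A'=\max(A,r^2G).
\]
On $Y_1$, the gradient of $H$ varies by $O(b|\xi_d|)$, and $|H|\lesssim A+G$. The hypothesis therefore gives $\Lambda\omega^h\lesssim A+G$, whence $A'\gtrsim\Lambda\omega^{h+2}$. We claim that
\begin{equation}\label{doubling}
|X|\lesssim(A/A')^{1/2}\,|\{y\in Y_1:|H|\lesssim A'\}|.
\end{equation}
We may assume $A'\gg A$. Cover $X$ by boundedly overlapping balls $\mathbb B$ of radius $r/2$ centered in $X$. They lie in $Y_1$.

Suppose the value $g$ of $|\nabla H|$ at the center satisfies $g\gg rb|\xi_d|$. Then $\nabla H$ is nearly constant on $\mathbb B$, and $g\gtrsim rG$. Thus $|X\cap\mathbb B|\lesssim r^{n-1}A/g$, while $|\mathbb B\cap\{|H|\le A'\}|\gtrsim r^{n-1}A'/g$.

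Otherwise $|H|\lesssim A'$ on $\mathbb B$, and $b|\xi_d|\sim G\gg1$. So we are not in the lowest class, and $|D^2H|\sim G$. The van der Corput sublevel estimate gives $|X\cap\mathbb B|\lesssim(A/A')^{1/2}|\mathbb B|$. This proves \eqref{doubling}.

Consequently,
\[
a^2|X|^2/A\lesssim\Lambda^{-1}(A'/\Lambda)^{2/h-1}\lesssim\Lambda^{-1}\omega^{-(h+2)(1-2/h)}.
\]
Since $(h+2)(1-2/h)=p-2$, this is \eqref{goal}. \qed

\section{Hyperplanes with high order of contact}\label{s:jets}

Let $V$ be a smooth map from an open subset of $\bR^n$ to Euclidean $\bR^{d+1}$, and put $P_\zeta=\zeta\cdot V$. Denote by $J^j_w\zeta$ the Taylor polynomial of degree $j$ of $x\mapsto P_\zeta(w+x)$, measured by the Euclidean norm of its coefficients. The letter $Z$ denotes a polynomial of degree at most $3$ with $Z(0)=0$, and $[Z^3]$ is the truncation of $Z^3$ to degree $5$.

\subsection{A dimension count}
The next lemma starts from the classical fact that the derivatives of a fundamental form belong to the preceding one; see \cite{GH}.

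\begin{lemma}\label{jets}
Let $k\ge3$. Let $\Pi_w$ be symmetric matrices depending smoothly on $w$ near $0$, with
\[
\Pi_w^2=\Pi_w+O(|w|^2),\qquad J_w^{k-1}\Pi_w=O(|w|^{k+1}).
\]
Suppose $J_0^{k-1}$ is injective on $\ker\Pi_0$, and $\fM\Pi(0)\ne0$. Then $d\ge2k-1$. If $k=3$ and $d\le6$, the following also hold.
\begin{enumerate}
\item[(i)] Among any three vectors $\zeta$ for which $J_0^3\zeta$ is the cube of a nonzero linear form, two are parallel.
\item[(ii)] Suppose $\zeta(w)$ and $Z_w$ are smooth, $|\zeta(w)|^2=1+O(|w|^2)$, $\nabla Z_0(0)\ne0$, and $J_w^5\zeta(w)=[Z_w^3]+O(|w|^6)$. Then $\fM\zeta(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal F=\operatorname{ran}\Pi_0=\ker J_0^{k-1}$. For $\zeta\in\mathcal F$, the polynomial $R_\zeta=J_0^k\zeta$ is a form of degree $k$, and
\[
P_{\Pi_w\zeta}(x)=R_\zeta(x-w)+O(|(x,w)|^{k+1}).
\]
Differentiating at $w=0$ gives, for $|\alpha|\le k$,
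\begin{equation}\label{diff}
P_{(\partial^\alpha\Pi)\zeta}(x)=(-1)^{|\alpha|}\partial^\alpha R_\zeta(x)+O(|x|^{k-|\alpha|+1}).
\end{equation}
Let $\cG_j$ be the span of the derivatives of order $k-j$ of all the $R_\zeta$.

There is no linear form $\ell$ with $\cG_k\subset\bR\ell^k$. Otherwise, for $v\in\ker\ell$, \eqref{diff} gives $J_0^{k-1}(\partial_v\Pi)\Pi_0=0$. Differentiating $\Pi^2=\Pi$ shows that $(\partial_v\Pi)\Pi_0$ maps into $\ker\Pi_0$, so it vanishes. By symmetry $\partial_v\Pi=0$, contradicting $\fM\Pi(0)\ne0$.

It follows that $\dim\cG_j\ge2$ for $1\le j<k$. Indeed, suppose $\dim\cG_j=1$. The first derivatives of a nonzero element of $\cG_{j+1}$ then span a line, so that element is a multiple of some $\ell^{j+1}$. Hence $\cG_j=\bR\ell^j$. For $v\in\ker\ell$, all derivatives of order $k-j$ of the form $\partial_vR_\zeta$ vanish. Thus $\partial_vR_\zeta=0$, which we have excluded.

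By \eqref{diff}, $J_0^{k-1}$ has rank at least $\sum_{j<k}\dim\cG_j\ge2k-1$. Therefore $1\le\dim\mathcal F\le d+2-2k$, which proves the first assertion.

Now let $k=3$ and $d\le6$, so that $\dim\mathcal F\le2$. If independent vectors of $\mathcal F$ have forms $\ell_1^3$ and $\ell_2^3$, they span $\mathcal F$, so $\ell_1,\ell_2$ are independent. Then $a\ell_1^3+b\ell_2^3$ is a cube only if $ab=0$. This proves (i).

For (ii), let $\ell$ be the linear part of $Z_0$, and put $\mathcal Z(w,x)=Z_w(x-w)$. Then $P_{\zeta(w)}(x)=\mathcal Z(w,x)^3+O(|(x,w)|^6)$. Take $v\in\ker\ell$ and $e$ with $\ell(e)=1$. The derivatives in $w$ at $w=0$ have the form
\[
\partial_v\mathcal Z=\ell'(x)+O(|x|^2),\qquad\partial_e\mathcal Z=-1+O(|x|),\qquad\partial_v^2\mathcal Z=a+O(|x|),
\]
with $\ell'$ linear and $a$ constant. Hence $\zeta$, $\partial_v\zeta$ and $\partial_v^2\zeta+a\partial_e\zeta$ belong to $\mathcal F$. Their forms are
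\[
\ell^3,\qquad3\ell^2\ell',\qquad6\ell(\ell')^2+\ell^2\ell''
\]
for some linear $\ell''$. These are independent unless $\ell'\in\bR\ell$, so $\ell'\in\bR\ell$. Since $\partial_v\zeta\perp\zeta$, a nonzero $\partial_v\zeta$ would span $\mathcal F$ together with $\zeta$, giving $\cG_3\subset\bR\ell^3$. Thus $\partial_v\zeta=0$ for all $v\in\ker\ell$.
\end{proof}

We shall use a \emph{stable version} of this lemma, for $k\le d$. Express injectivity as $AJ_0^{k-1}(1-\Pi_0)=1-\Pi_0$ with an auxiliary matrix $A$, and express each nonvanishing condition by introducing a reciprocal. Read the first assertion as saying that $\fM\Pi(0)=0$ when $d<2k-1$. Each assertion is then an implication between polynomial equations in the auxiliary variables and finitely many Taylor coefficients. These equations depend only on $d,n,k$. By (S4), if all variables are $O(B)$ and the hypotheses hold with error $O(\eta)$, then the conclusion holds with error $O(B^C\eta^c)$. The exponents do not depend on $V$.

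\subsection{A sublevel set estimate}

\begin{lemma}\label{sublevel}
Let $P=P_\zeta$ be a polynomial with bounded coefficients. Suppose that at every $w\in W\subset Q$ we have $|J_w^3\zeta|\ge1/L$, and $|J_w^5\zeta-[Z^3]|\ge1/L$ for all $Z$. Then, for $0<\delta\le1$,
\[
|\{w\in W:|P(w)|\le\delta\}|\lesssim L^C\delta^{1/2}\log(2/\delta).
\]
\end{lemma}

\begin{proof}
It suffices to work in a ball of radius $L^{-C}$ about a point $w_0\in W$. If $|J_{w_0}^2\zeta|\ge L^{-10}$, the van der Corput sublevel estimate applies. Otherwise, after a rotation, $|\partial_1^3P|\gtrsim1/L$ within distance $L^{-2}$ of $w_0$. So $\partial_1^2P$ vanishes on a graph $w_1=\varphi(w')$ passing within $O(L^{-9})$ of $w_0$. The derivatives of $\varphi$ up to order $6$ are $O(L^C)$. With $z=w_1-\varphi(w')$,
\[
P=b(w')+a(w')z+v(w)z^3,\qquad1/L\lesssim|v|\lesssim1.
\]
The last term is the cube of a smooth function vanishing on the graph. Hence the $5$-jet of $b+az$ has size $\gtrsim1/L$ at the point of the graph over $w_0'$. Therefore a derivative of $a$ of order at most $4$, or of $b$ of order at most $5$, has size $\gtrsim L^{-C}$ throughout our ball.

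Fix $w'$, and put $r=\max(|a|^{1/2},|b|^{1/3},\delta^{1/3})$. We claim that the set of $z$ with $|P|\le\delta$ has length $O((L\delta/r)^{1/2})$. Where $|z|\gtrsim r$, this follows from $|\partial_1^2P|\gtrsim r/L$. Where $|z|\ll r$, it is trivial if $r\lesssim\delta^{1/3}$; if not, then either $|\partial_1P|\ge r^2/2$ or $|P|\ge r^3/2>\delta$ there. This proves the claim.

Finally, $r^{-1/2}\lesssim\min((|a|+\delta)^{-1/4},|b|^{-1/6})$. The sublevel estimate for $a$ or $b$ gives $\int r^{-1/2}\,dw'\lesssim L^C\log(2/\delta)$.
\end{proof}

\section{Proof of Proposition \ref{key}: Decoupling and induction}\label{s:proof}

Let $p>2$ and $m=\lceil p\rceil-1$. By induction on $\lceil p\rceil$, starting from \eqref{L2}, we may use Proposition \ref{key} for $n=1$ at the exponent $m$. Our assumption is that $n=1$, or $d\le2m$, or $d\le6$. Write $\mathcal S=S_p(Y,\Omega)+\lambda^{-1}$, and set
\[
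K_i=L^{\kappa^{M-i}},\qquad0\le i\le M:=2+d(d^2+d+1).
\]
Here $\kappa>0$ is sufficiently small in terms of $d,n,p,\eps$. It is essential that $\kappa$ does not depend on degrees or complexities.

\begin{lemma}\label{onestep}
If $|Y|\ge1/\lambda$, then
\[
D_p(Y,\Omega)\lesssim L^C\mathcal S+\sup\theta^{-\eps}D_p(Y',\Omega').
\]
The supremum is over $0<\theta\le1/K_0$, sets $\Omega'\subset\Omega$, and semialgebraic $Y'\subset Y$ of bounded complexity with $|Y'|\le\theta|Y|$.
\end{lemma}

The lemma implies $D_p(Y,\Omega)\lesssim(\lambda|Y|)^\eps L^C\mathcal S$, and hence the proposition. Indeed, this bound follows from Lemma \ref{basic}(b) when $|Y|\le1/\lambda$. Lemma \ref{onestep} extends it from $|Y|\le K_0^l/\lambda$ to $|Y|\le K_0^{l+1}/\lambda$ with the same exponent $C$. The number of steps is independent of $\lambda$, so the complexities and implicit constants stay bounded.

To prove Lemma \ref{onestep}, we repeatedly split an admissible family by Lemma \ref{basic}(a). The costs along any chain of splittings multiply to $O(L^C)$. Call a piece \emph{terminal} if it has constant $O(L^C\mathcal S)$. For every other piece we record its total cost $N$ and the factor $\theta$ by which the measure decreases. We need
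\begin{equation}\label{budget}
\theta\le1/K_0,\qquad N\theta^\eps\lesssim1.
\end{equation}

\subsection{Charts}
Apply (S1) with $K_0^{-r}\le\lambda^{-3}$, split $Q$ into cubes of side $1/K_0$, and rescale. We obtain $O(K_0^n)$ charts $\phi:Q\to Y$, each within $O(\lambda^{-3})$ of a polynomial map in $C^1$. Assign to each $y\in Y$, measurably, one chart and one preimage $w=w(y)$. We may then regard cutoffs in $w$ as cutoffs in $y$.

Fix a chart. Choose a polynomial map $\tilde\Phi=\Phi\circ\phi+O(\lambda^{-3})$ such that the components of $V=(\tilde\Phi,1)$ are linearly independent. Then $P_\zeta=\zeta\cdot V$ satisfies $|P_\zeta-H_\zeta\circ\phi|\le1$ for $\zeta\in\Omega$.

Consider the Wronskians $\mathcal W=\det(\partial^{\alpha_0}V,\dots,\partial^{\alpha_d}V)$ with $|\alpha_i|\le d$. Let $\cE_0\subset Q$ be the set where
\[
|\partial^\alpha\mathcal W|>(K_1/(10n))^{|\alpha|}|\mathcal W|
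\]
for some $\mathcal W$ and $\alpha$. At such a point, some derivative $P$ of $\mathcal W$ satisfies $|\partial_iP|>K_1|P|/(10n)$. So $w_i$ is within $O(1/K_1)$ of a complex root of $P$ as a polynomial in that variable. Hence $|\cE_0|\lesssim1/K_1$.

Since $\det D\phi$ is within $O(\lambda^{-3})$ of a polynomial, and $\phi$ is boundedly many-to-one over its regular values,
\begin{equation}\label{jac}
\sigma:=\sup|\det D\phi|\lesssim|\phi(Q)|+\lambda^{-3}\lesssim|Y|.
\end{equation}
Split off $\cE_0$. The set $Y'=\phi(\cE_0)$ satisfies \eqref{budget} with $N=K_0^C$ and $\theta\sim1/K_1$.

Split the rest into cubes of side $1/K_1$. On a cube not contained in $\cE_0$, Taylor's formula gives $\sup|\mathcal W|\le2\inf|\mathcal W|$ for every $\mathcal W$. Rescale this cube to $Q$, keeping the notation $\phi,V,P_\zeta,\sigma$. Then \eqref{jac} still holds.

From now on, frequency space carries the Euclidean norm $\|\zeta\|=\|P_\zeta\|_{L^2(Q)}$. All derivatives of $P_\zeta$ are $O(\|\zeta\|)$ near $Q$. Any $d+1$ linearly independent polynomials have a nonzero Wronskian of the above kind. By compactness, an orthonormal system of bounded degree has one with supremum $\gtrsim1$. On our chart, that Wronskian is $\gtrsim1$ in absolute value everywhere. Therefore
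\begin{equation}\label{type}
|J_w^d\zeta|\gtrsim\|\zeta\|\qquad(w\in Q).
\end{equation}

The maps $J_w^j$, $0\le j<d$, have at most $d(d+1)$ singular values. So for each $w$ there is an index $2\le i\le M-d$ such that none of them lies in $(1/K_{i+d},1/K_i)$. Split $Q$ according to the least such $i$, and write $B_j=K_{i+d-j}$. Thus
\[
K_2\le B_d,\qquad B_{j-1}=B_j^{1/\kappa},\qquad B_0\le L.
\]
For $1\le k\le d$, let $\Pi_w^k$ be the orthogonal projection onto the span of the right singular vectors of $J_w^{k-1}$ with singular value at most $1/B_0$, including the kernel. Then
\begin{equation}\label{gap}
\|J_w^{k-1}\Pi_w^k\|\le1/B_0,\qquad\|\zeta-\Pi_w^k\zeta\|\le B_d|J_w^{k-1}\zeta|.
\end{equation}

Apply Lemma \ref{smooth}, with $K=K_2$ and $r=d+5$, to $\Pi^k$ and $B_0J^{k-1}\Pi^k$. We shall apply it once more in Section \ref{s:cubic}, to maps that also depend only on the chart. Split off the union $\cE_1$ of these exceptional sets now, before any further splitting. The set $\phi(\cE_1)$ satisfies \eqref{budget} with $N=K_1^C$ and $\theta\sim1/K_2$.

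Finally, split dyadically into $T/2\le\|\zeta\|\le2T$ with $1<T\lesssim\lambda$, and $\|\zeta\|\le2$ for $T=1$. If such a region contains some $\zeta\in\Omega$, then $|H_\zeta|\lesssim T$ on $\phi(Q)$. By \eqref{jac}, $\sigma^p/T\lesssim\mathcal S$.

Changing variables writes $u=\sigma\int_Qg_w'\,dw$, where $g_w'=\sigma^{-1}|\det D\phi(w)|g_{\phi(w)}$ at assigned points, and $g_w'=0$ elsewhere. This family is admissible for $\tilde\Phi$, with $\Delta+1$ in place of $\Delta$. Consequently,
\begin{equation}\label{terminal}
\text{a piece is terminal if $(g_w')$ has constant $O(L^C/T)$.}
\end{equation}
By Lemma \ref{basic}(b), the piece $T=1$ is terminal.

\subsection{The decoupling step}

\begin{lemma}\label{step}
Let $m<k\le d$. Let $R$ and $\eta$ be fixed powers of $\lambda$ with $R\ge K_2$ and $1/L\le\eta\le R^{-20d}$. Consider a piece and a semialgebraic field $\Pi$ of orthogonal projections. For each $y$ with $g_y\ne0$, suppose that the ball of radius $1/R$ about $w=w(y)$ lies in $Q$, that on this ball
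\[
\|\Pi\|_{C^2}\lesssim R,\qquad\|J^{k-1}\Pi\|_{C^1}\lesssim\eta,\qquad\fM\Pi\lesssim\eta,
\]
and that on the spectrum of $g_y$,
\[
\|\zeta\|\le2T,\qquad\|\zeta-\Pi_w\zeta\|\lesssim\eta T,\qquad|J_w^k\zeta|\ge T/R.
\]
Then the piece has constant $O(R^C\sup D_p(Y',\Omega'))$, where $\Omega'\subset\Omega$, and $Y'\subset Y$ is semialgebraic with $|Y'|\lesssim R^2\eta^{1/k}|Y|$.
\end{lemma}

\begin{proof}
\emph{Reduction to a line.} At cost $R^C$, localize $w$ and $\zeta/T$ to cubes of side $R^{-10}$. Fix $(w_0,\zeta_0)$ in the support of the resulting piece. Since $|J_{w_0}^{k-1}\zeta_0|\lesssim\eta T$, there is a unit vector $e$ for which $a=\partial_e^kP_{\zeta_0}(w_0)$ satisfies $|a|\gtrsim T/R$. Put $h_\zeta(s)=P_\zeta(w_0+se)$. For $\zeta$ in our cube,
\begin{equation}\label{top}
h_\zeta^{(k)}(s)=a(1+O(R^{-2}))\qquad(|s|\le R^{-3}).
\end{equation}

Differentiate $(\partial_e^{k-1}P_{\Pi_w\zeta_0})(w)$ with respect to $w$ in the direction $e$. The result at $w_0$ is $O(\eta T)$, which forces $\|\partial_e\Pi_{w_0}\|\gtrsim1/R$. So some matrix entry $\pi$ of $\Pi$ satisfies $|\partial_e\pi|\gtrsim1/R$ within distance $R^{-3}$ of $w_0$. Its level sets are graphs over $e^\perp$ with slope $O(R^2)$.

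Each $w$ in our cube is therefore joined to a point $w_0+s(w)e$ by a path of length $O(R^{-8})$ in a level set of $\pi$. A unit tangent $v$ to the path satisfies $\partial_v\pi=0$, so $|\partial_e\pi|\,\|\partial_v\Pi\|\lesssim\fM\Pi\lesssim\eta$. It follows that $\|\Pi_w-\Pi_{w_0+s(w)e}\|\lesssim\eta$. Hence, on the spectrum of $g_y$ and with $s=s(w(y))$,
\begin{equation}\label{low}
|h_\zeta^{(j)}(s)|\lesssim\eta T\qquad(0\le j<k).
\end{equation}

Partition the range of $s$ into intervals $I$ of length $\delta=\eta^{1/k}$. Let $u_I$ be the integral of $g_y$ over those $y$ with $s(w(y))\in I$. These sets of $y$ are disjoint. By \eqref{jac}, each lies in a semialgebraic set $Y_I\subset Y$ with $|Y_I|\lesssim R^2\delta|Y|$.

Let $\Omega_I$ consist of the $\zeta\in\Omega$ in our cube that satisfy \eqref{low} for some $s\in I$. Condition \eqref{top} and the case $j=k-1$ of \eqref{low} do not involve $\tau$. For a given $\xi$, they confine $s$ to an interval of length $O(R\eta)=O(\delta)$. So the subfamilies have majorants $F_I$ with $\sum_I\|F_I\|_2^2\lesssim\|F\|_2^2$.

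\emph{Decoupling.} We claim that functions $v_I$ with spectrum in the $T/L$-neighborhood of $\Omega_I$ satisfy
\begin{equation}\label{dec}
\Big\|\sum_Iv_I\Big\|_q\lesssim R^C\Big(\sum_I\|v_I\|_q^2\Big)^{1/2}.
\end{equation}
Both \eqref{top} and \eqref{low} persist on these neighborhoods. We use the iteration of Pramanik--Seeger \cite{PS}. Let $I'$ be an interval of length $r\ge R\delta$ in the range of $s$, and let $s_0\in I'$. By Taylor's formula, the frequencies belonging to $s\in I'$ satisfy
\[
\frac{j!\,h_\zeta^{(k-j)}(s_0)}{ar^j}=\Big(\frac{s_0-s}{r}\Big)^j+O(R^{-2})\qquad(1\le j\le k).
\]
The left side is linear in $\zeta$. The theorem of Bourgain--Demeter--Guth \cite{BDG} gives $\ell^2L^q$ decoupling of the $O(\varrho^k)$-neighborhood of the moment curve in $\bR^k$ into arcs of length $\varrho$. Its constant is $O(\varrho^{-\eps'})$ for every $\eps'>0$, provided $2\le q\le k(k+1)$. Here $q\le2k-2$.

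In cylindrical form, this theorem decouples $I'$ into intervals of length $R^{-2/k}r$. After boundedly many rounds the length is at most $R\delta$. For small $\eps'$, the total loss is $O(R)$. The triangle inequality then completes \eqref{dec}.

\emph{The weights.} Choose the weights $U_I$ from the definition of $D_p(Y_I,\Omega_I)$. By disjointness in $y$, the sum $U=\sum_IU_I$ has the form required in \eqref{weighted}.

Tile $\bR^{d+1}$ by cubes $\mathbb B$ of side $L/T$ in the norm dual to $\|\cdot\|$. Let $b_I$ be the value of $U_I$ at the center of $\mathbb B$, omitting those $I$ with $U_I=0$. By slowness, $U_I\sim b_I$ on $\mathbb B$, and $U_I/b_I$ grows at most polynomially away from $\mathbb B$.

Take a Schwartz function $\chi_{\mathbb B}$ adapted to $\mathbb B$, with $|\chi_{\mathbb B}|\gtrsim1$ on $\mathbb B$ and spectrum in $\{\|\zeta\|\le T/L\}$. Since $q/2=p-1$, \eqref{dec} and H\"older's inequality give
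\begin{align*}
\int_{\mathbb B}|u|^qU^{2-p}
&\lesssim R^C\Big(\sum_Ib_I\Big)^{2-p}\Big(\sum_I\|\chi_{\mathbb B}u_I\|_q^2\Big)^{p-1}\\
&\le R^C\sum_Ib_I^{2-p}\|\chi_{\mathbb B}u_I\|_q^q.
\end{align*}
Summing over $\mathbb B$, we obtain
\[
\int|u|^qU^{2-p}\lesssim R^C\sum_I\int|u_I|^qU_I^{2-p}\lesssim R^C\sup_ID_p(Y_I,\Omega_I)\,\|F\|_2^2.\qedhere
\]
\end{proof}

The splittings that precede each application of Lemma \ref{step} cost $O(R^C)$ in total. We shall always have $\eta\le R^{-c/\kappa}$. Thus \eqref{budget} holds for these pieces when $\kappa$ is small.

\subsection{Decomposition by order of contact}
If $m\ge d$, then by \eqref{type} only the first case below occurs. Otherwise, split successively with the multipliers $\beta(B_j|J_w^j\zeta|/T)$ for $j=m,\dots,d$. The last one vanishes by \eqref{type}. We obtain one piece on which $|J_w^m\zeta|\ge T/L$, and for each $m<k\le d$ a piece on which
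\begin{equation}\label{order}
|J_w^{k-1}\zeta|\le2T/B_{k-1},\qquad|J_w^k\zeta|\ge T/B_k.
\end{equation}

\emph{Contact of order at most $m$.} Localize $w$ and $\zeta/T$ to cubes of side $L^{-2}$. For a fixed unit vector $e$ and a fixed $j\le m$, we then have $|\partial_e^jP_\zeta|\gtrsim T/L$ on a ball containing the cube in $w$. On each segment in this ball parallel to $e$, the sublevel estimate gives $S_m\lesssim L/T$. By the case $n=1$ at the exponent $m$ and Lemma \ref{basic}(b), the segment has $D_p\lesssim L^C/T$.

Partition the cube into tubes parallel to $e$ of width $\lambda^{-2}$. The averages of $g_w'$ over the cross-sections of a tube form an admissible family on its axis, with $\Delta+2$ in place of $\Delta$. Use the resulting densities $\nu$ on the whole cross-sections. The cross-sectional measures of the tubes sum to $O(1)$, so \eqref{subadd} gives constant $O(L^C/T)$. By \eqref{terminal}, this piece is terminal.

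\emph{Contact of order $k>m$.} By \eqref{gap} and \eqref{order}, $\|\zeta-\Pi_w^k\zeta\|\le2B_dT/B_{k-1}$. If $n=1$, then $\fM\Pi^k=0$. If $d<2k-1$, the stable version of Lemma \ref{jets} gives
\[
\fM\Pi^k\lesssim B_d^CB_0^{-c}\le1/B_1
\]
on the balls provided by Lemma \ref{smooth}. In both cases, Lemma \ref{step} applies with $\Pi=\Pi^k$, $R=B_k^2$ and $\eta=B_{k-1}^{-1/2}$.

This covers every $k$ when $n=1$ or $d\le2m$. It remains to treat $m=2$, $k=3$, $d\le6$.

\subsection{Cubic contact}\label{s:cubic}
Include the indicator of the set $\{\fM\Pi^3\le1/B_2\}$ in the second application of Lemma \ref{smooth}. On this set, Lemma \ref{step} applies exactly as above. So we may assume that $\fM\Pi^3>1/B_2$.

Call a unit vector $\zeta$ \emph{cubic} at $w$ if
\[
|J_w^3\zeta|\ge1/(2B_3),\qquad|J_w^5\zeta-[Z^3]|\le1/B_1\quad\text{for some }Z.
\]
Comparing terms of degrees $3$, $4$ and $5$ shows that $|\nabla Z(0)|^{-1}$ and the coefficients of $Z$ are $O(B_3^C)$. By the stable version of Lemma \ref{jets}(i), among any three cubic vectors, two satisfy $|\zeta\wedge\zeta'|\le B_1^{-c}$.

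Where cubic vectors exist, choose one, $\zeta^1(w)$, semialgebraically. Choose a second one, $\zeta^2(w)$, with $|\zeta^1\wedge\zeta^2|>B_1^{-c}$ if possible, and put $\zeta^2=\zeta^1$ otherwise. Every cubic vector is then within $B_1^{-c}$ of $\bR\zeta^1(w)\cup\bR\zeta^2(w)$. Choose corresponding polynomials $Z_w^1,Z_w^2$ semialgebraically as well.

The other maps in the second application of Lemma \ref{smooth} are
\[
\zeta^l,\qquad B_3^{-C}Z^l,\qquad B_1\big(J^5\zeta^l-[(Z^l)^3]\big)\qquad(l=1,2).
\]
On the resulting balls, the hypotheses of Lemma \ref{jets}(ii) hold with variables $O(B_2^C)$ and errors $O(B_2^C/B_1)$. Hence $\fM\zeta^l\lesssim B_1^{-c}$, after decreasing $c$.

Let $\Theta_w^l$ be the orthogonal projection onto $\bR\zeta^l(w)$, and let $\eta=B_1^{-c/2}$, where we take $c\le1$. Split successively with the two multipliers $\beta(\|\zeta-\Theta_w^l\zeta\|/(\eta T))$. Lemma \ref{step} applies to the first two pieces, with $\Pi=\Theta^l$ and $R=B_2$.

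On the remaining piece, $\zeta/\|\zeta\|$ is not cubic at $w$, although \eqref{order} holds. Localize $w$ and $\zeta/T$ to cubes of side $L^{-2}$. Lemma \ref{sublevel} then applies to $P_\zeta/\|\zeta\|$ on the whole cube in $w$, and gives $S_2\lesssim L^C/T$ in the chart. By \eqref{L2}, Lemma \ref{basic}(b) and \eqref{terminal}, this piece is terminal.

This proves Lemma \ref{onestep}, and with it Proposition \ref{key}. \qed

\appendix

\section{Proof of Proposition \ref{example}}

The example adapts Varchenko's mechanism for the failure of semicontinuity \cite{V}. Write $y=(s,y_2,\dots,y_5)$ and $z=(y_j-s^j)_{j=2}^5\in\bR^4$. Let $\Gamma$ be the graph of $1+\gamma$ near $y=0$, where
\[
\gamma(y)=(|z|^2-s^{58})^4+s^{232}\sim|z|^8+s^{232}.
\]
It is transversal near $y=0$. We take the density of $\mu$ to be positive there.

Every point of the algebraic set $\{D^2\gamma=0\}$ close to $0$ is joined to $0$ by a piecewise smooth path in that set. Along the path $\nabla\gamma=0$, and hence $\gamma=0$. Thus $D^2\gamma(y)\ne0$ for small $y\ne0$. So every hyperplane has contact of order at most $2$ at every point, except for $\{x_6=1\}$ at $y=0$. In that case, $\gamma^{-1/p}\lesssim|z|^{-8/p}$. This proves local integrability for every hyperplane and every $p>2$.

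For small $r>0$, let $\sum_{j=0}^5c_js^j$ be the Taylor polynomial of $s^{232}$ of degree $5$ at $s=r$. Then $|c_j|\lesssim r^{227}$. Put $\ell(y)=c_0+c_1s+\sum_{j=2}^5c_jy_j$. For $s\sim r$,
\[
|\gamma(y)-\ell(y)|\lesssim(|z|^2-s^{58})^4+r^{226}|s-r|^6+r^{227}|z|.
\]
The right side is $O(r^{256})$ on the set
\[
|s-r|\le r^5,\qquad\big||z|-s^{29}\big|\le r^{35},
\]
whose measure is comparable to $r^{5+87+35}=r^{127}$. The hyperplanes $x_6=1+\ell(y)$ stay away from the origin. So the necessary condition \eqref{slab} requires $r^{127}\lesssim r^{256/p}$, that is, $p\ge256/127$. \qed

\end{document}
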